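\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[theo]{Definition}
\newtheorem{nota}[theo]{Notation}
\newtheorem{ex}[theo]{Example}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\ot}{\otimes}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rad}{rad}

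\title{\textsc{Tensor products of simple modules over the Drinfel'd doubles of pointed Hopf algebras}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $H$ be a finite-dimensional complex Hopf algebra which is pointed or, more generally, whose coradical is a Kac algebra. We prove that the square of the braiding controls the tensor product of any two simple modules over the Drinfel'd double $\D(H)$. Its monodromy filtration has semisimple layers, and a direct summand on which its largest Jordan block has size $a+1$ has Loewy length exactly $2a+1$. We also show that the quiver of $\D(H)$ is bipartite, and that a simple module is a splitting trace module precisely when its block has the same Loewy length as the principal block. The proofs use Hodge theory and no classification results.
\end{abstract}

{\flushleft\bf Mathematics Subject Classification (2020):} 16T05, 17B37, 18M15, 16G10, 32S35, 32S60.

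\section{Introduction}

This paper concerns the tensor product of two simple modules over a Drinfel'd double. Such a product is usually not semisimple, and its composition factors do not by themselves tell us how it is put together.

K. Erdmann, E.L. Green, N. Snashall and R. Taillefer \cite{EGST} decomposed these products for the doubles of the duals $\Lambda_{n,d}$ of the extended Taft algebras, following work of H-X. Chen \cite{Ch}. Every indecomposable summand turned out to be simple or projective. They asked whether tensor products of simple modules over Drinfel'd doubles have general properties. Further families have been studied since: the doubles of pointed Hopf algebras of rank one by H. Sun, H-X. Chen and Y. Zhang \cite{SCZ}, and examples over dihedral groups by G.A. Garc\'ia and C. Vay \cite{GV}. B. Pogorelsky and C. Vay \cite{PV} found, over the symmetric group on three letters, summands which are neither simple nor projective. A general answer must therefore take a different form.

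We give such an answer for the double of every finite-dimensional pointed or basic Hopf algebra over $\cc$, with no restriction on the group involved. The exact hypothesis, which is weaker, is in Definition \ref{admissible}. Let $L$ and $L'$ be simple modules, and let $N$ be the logarithm of the unipotent part of the squared braiding of $L\ot L'$. We prove that the monodromy filtration of $N$ has semisimple layers (Theorem \ref{main}), and that $N$ determines the Loewy length of every summand (Corollary \ref{loewy}). In particular, $L\ot L'$ is semisimple if and only if the squared braiding is diagonalisable.

The same method gives information on the algebra itself. In each block the indecomposable projective modules share a Loewy length $2m+1$, and the simple modules carry signs which prescribe the parity of the degrees of all their extensions (Theorem \ref{parity}). Moreover, the trivial module is a summand of $L\ot L^*$ exactly when $m$ is as large as possible for the block of $L$ (Theorem \ref{split}). Statements of this last kind were proved by V. Serganova for certain Lie superalgebras \cite{Se}, and by C. Drupieski, D. Nakano and B. Parshall for small quantum groups \cite{DNP}.

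Our tools have the following origins. R. Bezrukavnikov, M. Finkelberg and V. Schechtman \cite{BFS} described modules over small quantum groups by factorizable sheaves, with the tensor product given by nearby cycles. M. Kapranov and V. Schechtman \cite{KS} described all connected graded braided bialgebras by such sheaves. They proposed a version for Yetter-Drinfel'd modules, which we deduce from their theorem. Z.Y. Ma \cite{Ma} has studied weight filtrations in their setting. The use of weights on nearby cycles to obtain semisimple layers goes back to O. Gabber and to A. Beilinson and J. Bernstein \cite{BB}; see \cite{Bez,FH} for related results on other tensor categories. The signs in Theorem \ref{parity} come from comparing the Hodge-Riemann relations with the symmetrising form of the double.

Section \ref{modules} contains the algebraic preliminaries, and Section \ref{sheaves} translates modules into perverse sheaves. The three theorems are proved in Sections \ref{tensor} to \ref{splitting} for bosonisations of Nichols algebras. The Appendix reduces the general case to that one, by deducing from Theorem \ref{parity} that $H$ or its dual is a cocycle deformation of such a bosonisation. We do not treat fields of positive characteristic, nor the doubles of arbitrary Hopf algebras.

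\section{Modules over the Drinfel'd doubles}\label{modules}

\subsection{Preliminaries}

The base field is $\cc$. Hopf algebras and modules are finite-dimensional.

\begin{dfn}\label{admissible}
A {\bf Kac algebra} is a Hopf algebra admitting a $C^*$-algebra structure for which the comultiplication is a $*$-homomorphism. We call a Hopf algebra $H$ {\bf admissible} if the coradical of $H$, or of $H^*$, is a Hopf subalgebra and a Kac algebra.
\end{dfn}

Group algebras and their duals are Kac algebras, so pointed, copointed and basic Hopf algebras are admissible.

Let $D=\D(H)$, with Drinfel'd element $u$ and braiding $c$. We write $c^2$ for $c_{Y,X}c_{X,Y}$. Conjugation by $u$ is the square of the antipode, which has finite order. Hence the unipotent part $u_{\rm un}$ of $u$ is central, and we set $N=-\log u_{\rm un}$. On $X\ot Y$ the element $u$ acts as the product of the commuting operators $c^{-2}$ and $u\ot u$. Therefore
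\begin{equation}\label{N}
N_{X\ot Y}=N_X\ot1+1\ot N_Y+\log (c^2)_{\rm un}.
\end{equation}
Since $N$ kills simple modules, it acts on a tensor product of two simple modules as $\log(c^2)_{\rm un}$. As $D$ has no nonzero primitive elements, $N$ is the only central element satisfying (\ref{N}). So $N$ is preserved by braided equivalences, and changes sign when the braiding is reversed.

\begin{dfn}
The {\bf monodromy filtration} of a module is the unique finite increasing filtration $M$ by submodules such that $NM_k\subseteq M_{k-2}$ and $N^k:\gr^M_k\to\gr^M_{-k}$ is bijective for all $k\geq0$.
\end{dfn}

All module homomorphisms preserve this filtration.

\begin{nota}
The algebra $D$ is symmetric (see \cite[Section 1]{EGST}). We fix a symmetrising form. It defines traces $\epsilon$ on the endomorphism algebras of projective modules, with $\epsilon(fg)=\epsilon(gf)$. If $L$ is simple with projective cover $P(L)$, we set
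$$m(L)=\max\{m\mid N^mP(L)\neq0\},\qquad \eta(L)=\epsilon\big(N^{m(L)}|_{P(L)}\big).$$
\end{nota}

\subsection{Graded modules}

{\it Until the Appendix, all proofs concern the following case.} Let $K$ be a Kac algebra and let $\V$ be the category of Yetter-Drinfel'd modules over $K$. Let $B$ be the Nichols algebra of some $V\neq0$ in $\V$, assumed finite-dimensional with top degree $t$. We take $H=B\#K$.

The category $\V$ is semisimple. Its objects have inner products for which they are $*$-representations of $\D(K)$ and the braiding is unitary. The Drinfel'd element of $\D(K)$ has finite order \cite{EG}.

Modules over $D$ are Yetter-Drinfel'd modules over $B$ in $\V$ \cite{Bes}. Let $\C$ be the category of $\mathbb Z$-graded ones. For $\lambda=(U,r)$, with $U$ simple in $\V$ and $r\in\mathbb Z$, there are a standard module $\Delta(\lambda)$ and a costandard module $\nabla(\lambda)$. They are respectively the free $B$-module and the cofree $B$-comodule on $U$, placed in degree $r$. We extend this notation additively in $U$. Let $L(\lambda)$ be the image of the canonical map $\Delta(\lambda)\to\nabla(\lambda)$. The following facts are standard consequences of the triangular decomposition of $D$ (see \cite{BT,Va}).

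\begin{enumerate}[(i)]
\item The $L(\lambda)$ are the simple objects of $\C$. Forgetting the grading gives all simple $D$-modules and preserves projective covers. The group $\Ext^i_D$ is the sum of the groups $\Ext^i_\C$ over all shifts of the second argument.
\item If $X$ lives in degrees $\geq r$, then $\Hom(\Delta(\lambda),X)=\Hom_\V(U,X_r)$ and the higher Ext groups vanish. The dual statement holds for $\nabla(\lambda)$.
\item For all $X$, we have $\Ext^i_\C(X,\nabla(\lambda))=\Hom_\V(\Tor^B_i(\cc,X)_r,U)$.
\end{enumerate}

\begin{lemma}\label{ext}
If $\Ext^s_\C(X,Y)\neq0$, then there are $\mu$ and $i+j=s$ such that $\Ext_\C^i(X,\nabla(\mu))$ and $\Ext_\C^j(\Delta(\mu),Y)$ are both nonzero.
\end{lemma}

\begin{proof}
Let $Z$ be a bounded complex whose cohomology lies in cohomological degrees $\leq0$ and internal degrees $\geq r$. By (ii) there is a morphism $\bigoplus_i\Delta(H^{-i}(Z)_r,r)[i]\to Z$ in the derived category which is bijective on cohomology in internal degree $r$. Its cone $Z'$ has the same properties as $Z$, with $r+1$ in place of $r$. Moreover $\Tor_i^B(\cc,Z)_r=H^{-i}(Z)_r$, while $Z$ and $Z'$ have the same Tor in degrees $>r$.

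Starting from $X$ and iterating, we get a triangle $X'\to X\to Z$. Here $Z$ lives in arbitrarily high internal degrees, and $X'$ is an iterated extension of objects $\Delta(\mu)[i]$ with $\Ext^i(X,\nabla(\mu))\neq0$. The first $s+1$ terms of a minimal injective resolution of $Y$ are finite-dimensional, so eventually $\Hom(Z,Y[s])=0$. Then $\Hom(X',Y[s])\neq0$, which gives the result.
\end{proof}

\subsection{Projective modules inside tensor products}

Let $g$ generate a cyclic group of prime order $p$, and put $K'=K\ot\cc\langle g\rangle$. We make $V$ a Yetter-Drinfel'd module over $K'$ by giving it degree $g$ and trivial $g$-action. Let $\C'$ be the corresponding category of graded modules.

The element $g$ is central in the new double. So $\C'$ is a direct sum of subcategories, indexed by the eigenvalue $\zeta$ of $g$ and by the difference modulo $p$ between the two degrees. The subcategory on which both invariants are trivial is the braided category $\C$, with the same operator $N$.

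\begin{lemma}\label{summand}
For large $p$, each indecomposable projective object of $\C$ is a summand of a projective object of $\C$ of the form $Q\ot L'$, with $Q$ and $L'$ simple in $\C'$.
\end{lemma}

\begin{proof}
The eigenvalue $\zeta$ of $g$ on $U$ multiplies the squared braiding of $V$ and $U$. The canonical map $\Delta(U,r)\to\nabla(U,r)$ is thus an endomorphism of $B\ot U$ which is polynomial in $\zeta$ and equals the identity at $\zeta=0$. Only finitely many polynomials occur, and they do not depend on $p$. For large $p$ we may therefore choose a $p$-th root of unity $\zeta$ at which all these maps are invertible.

The simple modules with this eigenvalue are then both standard and costandard. By (iii) they have no extensions, so they are projective. Let $Q$ be one of them. Given $\lambda$, choose a simple submodule $L'$ of ${}^*Q\ot L(\lambda)$. The projective module $Q\ot L'$ maps onto $L(\lambda)$. It lies in a single one of the subcategories above, hence in $\C$.
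\end{proof}

\section{Interpretation of modules as perverse sheaves}\label{sheaves}

\subsection{Systems of perverse sheaves}

Consider a $\cc$-linear abelian braided category with exact tensor product. A {\bf factorizable sheaf} with values in it is a family of perverse sheaves $\mathcal A_w$ on the spaces $\Sym^w(\cc)$, smooth along the diagonal stratification, with $\mathcal A_0=\one$. For disjoint discs $\Omega_i$ it is equipped with isomorphisms
$$\mathcal A_{w_1+\dots+w_k}\cong\mathcal A_{w_1}\boxtimes\dots\boxtimes\mathcal A_{w_k}\quad\text{over }\textstyle\prod_i\Sym^{w_i}(\Omega_i).$$
These are associative and vary locally constantly with the discs, the right hand side having the monodromy given by the braiding \cite[Section 3.2]{KS}.

\begin{theo}[{\cite[Sections 3.3 and 4]{KS}}]\label{KS}
Graded bialgebras $A=\bigoplus_{w\geq0}A_w$ with $A_0=\one$ form a category equivalent to that of factorizable sheaves. The Nichols algebra of $V$ corresponds to the intersection complexes of the local systems $V^{\ot w}$.
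\end{theo}

The sheaf $\mathcal A_w$ is an explicit complex built from the structure maps of $A$ and the braiding, so its formation commutes with exact braided functors. Its stalk at the origin is the reduced bar complex in degree $w$. Thus
\begin{equation}\label{bar}
H^{-j}(\mathcal A_w)_0=\Tor_j^A(\one,\one)_w.
\end{equation}
We write $(\B_n)$ for the factorizable sheaf of $B$.

Fix a large integer $\ell$. We say that a graded module is {\bf in range} if it lives in degrees $0,\dots,\ell-t$. Each argument below involves finitely many modules and is unaffected by shifts, so we may always assume that they are in range.

\begin{dfn}
A {\bf system} is a family $\X=(\X_n)_{0\leq n\leq\ell}$ of $\V$-valued perverse sheaves on the spaces $\cc\times\Sym^n(\cc)$. The first coordinate is called the {\bf mark}. The sheaves are smooth along the stratification by coincidences, and have factorization isomorphisms
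$$\X_{n_0+\dots+n_k}\cong\X_{n_0}\boxtimes\B_{n_1}\boxtimes\dots\boxtimes\B_{n_k}$$
as above, with the mark in the first disc. Systems form an abelian category $\F$.
\end{dfn}

\begin{prop}\label{functor}
There is an exact fully faithful functor $F=(F_n)$ from modules in range onto a Serre subcategory of $\F$, such that
\begin{equation}\label{stalk}
H^{-1-i}(F_nX)_0=\Tor_i^B(\cc,X)_n.
\end{equation}
\end{prop}

\begin{proof}
We obtain marks by giving some points a large multiplicity. Let $\Gamma$ be the set of pairs $(n,I)$ with $0\leq n\leq\ell$ and $I\subseteq\{1,2\}$. Let $\V_\Gamma$ be the braided category of $\Gamma$-graded objects of $\V$. Degrees are added by $(n,I)+(n',I')=(n+n',I\cup I')$, and the product is zero if $n+n'>\ell$ or $I\cap I'\neq\emptyset$. The function
$$w(n,I)=n+(\ell+1)\textstyle\sum_{i\in I}i$$
is additive and injective.

We apply Theorem \ref{KS} to the connected bialgebras in $\V_\Gamma$, graded by $w$. By (\ref{bar}) and induction on $w$, they correspond to the factorizable sheaves whose part of degree $(n,I)$ lies on $\Sym^{w(n,I)}(\cc)$. By factorization, this part is supported on the divisors $\partial+(\ell+1)\sum_{i\in I}i[z_i]$ with $\partial\in\Sym^n(\cc)$. Since $w$ is injective, these form a closed subset homeomorphic to $\cc^I\times\Sym^n(\cc)$. Each element of $I$ thus contributes a mark.

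The bialgebras whose part with $I=\emptyset$ is the truncation of $B$ are the biproducts $A'\rtimes B$, where $A'$ is a bialgebra in Yetter-Drinfel'd modules over $B$ \cite{Bes}. Fix $I\neq\emptyset$ and take $A'=\one\oplus X$, with $X$ in the degrees $(n,I)$. We obtain an equivalence $F^I$ from Yetter-Drinfel'd modules truncated at degree $\ell$ to $\F$. (For $I=\{1,2\}$ the two marks coincide on the support.)

The truncated modules which vanish above degree $\ell-t$ are exactly the modules in range, and they form a Serre subcategory. The part of degree $I$ of the bar complex of $A'\rtimes B$ is, up to a shift by one, the two-sided bar complex of the Hopf bimodule $X\ot B$. This bimodule is free on the right, so (\ref{bar}) gives (\ref{stalk}). Each $F^I$ therefore has the stated properties, and we put $F=F^{\{1,2\}}$.
\end{proof}

Let $Z_r\subseteq\cc\times\Sym^n(\cc)$ be the locus where at least $r$ points lie at the mark. By (\ref{stalk}) and factorization, $X$ lives in degrees $\geq r$ if and only if $FX$ is supported on the loci $Z_r$. In that case $F_rX$ is the constant sheaf $X_r[1]$ on the line $Z_r$. On $Z_r\setminus Z_{r+1}$ the sheaf $F_nX$ is then locally $X_r[1]\boxtimes\B_{n-r}$.

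\begin{lemma}\label{IC}
Let $\lambda=(U,r)$ and let $j:Z_r\setminus Z_{r+1}\to Z_r$ be the inclusion.
\begin{enumerate}[(a)]
\item For $n\geq r$, the sheaf $F_nL(\lambda)$ is the intersection complex on $Z_r$ of the local system with fibre $U\ot V^{\ot(n-r)}$ whose monodromy is given, up to signs, by the braiding.
\item If all the $F_nX$ are semisimple perverse sheaves, then $X$ is semisimple.
\item $F\Delta(\lambda)=j_!j^*FL(\lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Taking the largest subobject or quotient supported on $Z_{r+1}$ is a local operation which commutes with $-\boxtimes\B_n$. So it takes systems to systems.

(a) For $FL(\lambda)$ both operations give zero, by simplicity. Hence $F_nL(\lambda)$ is the intermediate extension of a sheaf which is locally $U[1]\boxtimes\B_{n-r}$.

(b) Let $r$ be the lowest degree of $X$. Separate the simple summands of the $F_nX$ which are supported on $Z_{r+1}$ from the others. This gives $X=X'\oplus X''$, where $X''$ lives in degrees $>r$ and $X'$ has no nonzero submodule or quotient living in those degrees. Then $X'$ is the image of $\Delta(X_r,r)\to\nabla(X_r,r)$, so it is semisimple. Induction applies to $X''$.

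(c) Since $\Delta(\lambda)$ is free over $B$, (\ref{stalk}) and factorization show that the stalks of $F\Delta(\lambda)$ vanish on $Z_{r+1}$. Elsewhere $F\Delta(\lambda)\to FL(\lambda)$ is an isomorphism.
\end{proof}

The lemma holds for each $F^I$. So these functors agree, up to isomorphism, on simple modules and hence on projective modules.

\subsection{Nearby cycles and duality}

Let $\X^1,\dots,\X^s$ be systems. On the open subset of $\cc^s\times\Sym^n(\cc)$ where the marks $z_1,\dots,z_s$ are distinct, we define a perverse sheaf $G(\X^1,\dots,\X^s)_n$. Surround the points of a configuration by small disjoint discs, and take the external product of $\X^i$ on the disc containing $z_i$ and of $\B$ on the unmarked discs. The factorization isomorphisms and the braiding glue these products together.

Let $f=z_1-z_2$, and let $\psi_f$ be the perverse nearby cycle functor, with all eigenvalues of its monodromy $T$ included. It is exact and local, and it commutes with $-\boxtimes\B_n$. Therefore
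$$\X*\Y:=\psi_f\,G(\X,\Y)$$
is a system, which depends exactly on $\X$ and $\Y$.

\begin{prop}\label{fusion}
There is an isomorphism $F(X\ot Y)\cong F^{\{1\}}X*F^{\{2\}}Y$ under which $c^2$ corresponds to $T^{\pm1}$. The sign depends only on orientation conventions.
\end{prop}

\begin{proof}
Following \cite{Bei}, we express both sides as kernels. Write $G=G(F^{\{1\}}X,F^{\{2\}}Y)$. Choose a polynomial $h$ with $h(0)\neq0$ which annihilates $c^{\pm2}$ and $T^{\pm1}$, and put $\mathcal O=\cc[\tau]/(h)$. We modify $\V_\Gamma$ in two ways. The components with $1\in I$ are required to be $\mathcal O$-modules. The braiding $c_{Z,Z'}$ is multiplied by $\tau$ when the degree of $Z$ contains $1$ and that of $Z'$ contains $2$. Theorem \ref{KS} still applies.

Consider the bialgebras $A'$ with $X\ot\mathcal O$ in degree $\{1\}$, with $Y$ in degree $\{2\}$, and with an arbitrary part of degree $\{1,2\}$. The truncated tensor algebra is initial among them. Its primitive part in degree $\{1,2\}$ is
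\begin{equation}\label{ker1}
\ker\begin{pmatrix}1&c\\ \tau c&1\end{pmatrix}\cong\ker\big(1-\tau c^2\mid X\ot Y\ot\mathcal O\big).
\end{equation}

The corresponding sheaves are the factorizable extensions across $f=0$ of $G\ot f^*J$, where $J$ is the local system on $\cc^\times$ with fibre $\mathcal O$ and monodromy $\tau^{\pm1}$. The initial one is the extension by zero. The primitive part (\ref{ker1}) is the universal object $Z$ of degree $\{1,2\}$ for which $\one\oplus Z$ maps to $A'$ as a bialgebra. So it corresponds to the largest subobject of the extension by zero which is supported on $f=0$. This subobject consists of the monodromy invariants in the nearby cycles, that is, it equals
\begin{equation}\label{ker2}
\ker\big(1-\tau^{\pm1}T\mid\psi_fG\ot\mathcal O\big).
\end{equation}
Since $\mathcal O$ is a Frobenius algebra, the choice of $h$ shows that (\ref{ker1}) is $X\ot Y$ with $\tau$ acting as $c^{-2}$. In the same way (\ref{ker2}) is $\psi_fG$ with $\tau$ acting as $T^{\mp1}$.
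\end{proof}

Let $(-)^\vee$ denote the complex conjugate of the Verdier dual. The braiding of $\V$ is unitary, so the inner product of $V$ gives a factorizable isomorphism $\B\cong\B^\vee$. Thus $\X\mapsto\X^\vee$ is an exact antilinear duality on $\F$. By Lemma \ref{IC}(a), the inner product of $U$ gives $FL(\lambda)\cong(FL(\lambda))^\vee$. We record two consequences.

First, modules in range carry a duality fixing the simple modules. By (ii), it interchanges $\Delta(\mu)$ and $\nabla(\mu)$. We may assume that the first $i+2$ terms of the relevant projective resolutions are in range, and so
\begin{equation}\label{dual}
\dim\Ext^i_\C(\Delta(\mu),L(\lambda))=\dim\Ext^i_\C(L(\lambda),\nabla(\mu)).
\end{equation}
Second, if $L$ and $L'$ are simple, then $G(FL,FL')$ is self-dual. Nearby cycles commute with duality, so we obtain a $T$-invariant isomorphism of systems
\begin{equation}\label{pairing}
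F(L\ot L')\cong F(L\ot L')^\vee .
\end{equation}
We write $\dagger$ for adjoints with respect to these self-dualities. The adjoint of a module homomorphism is again a module homomorphism, and $N^\dagger=-N$.

\section{Tensor product of two simple modules}\label{tensor}

Our principal result is the following.

\begin{theo}\label{main}
Let $H$ be admissible and let $L$, $L'$ be simple $\D(H)$-modules. Then $\gr_k^M(L\ot L')$ is semisimple for every $k$.
\end{theo}

\subsection{Hodge systems}

We use M. Saito's mixed Hodge modules \cite{Sa1,Sa2} with real coefficients, equipped with an action of $\cc$ by endomorphisms. Their underlying perverse sheaves are then complex, and we take tensor products over $\cc$. On a point, Deligne's splitting gives a bigrading $\HH=\bigoplus\HH^{p,q}$ of the underlying complex vector space. It is functorial, compatible with tensor products, and splits the weight filtration $W$. An antilinear morphism of pure Hodge structures interchanges $p$ and $q$.

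Besides the six operations and their effect on weights, we need two results of \cite{Sa1,Sa2}.

\begin{enumerate}[{\bf (I)}]
\item Let a unitary local system with quasi-unipotent local monodromies be given on a smooth Zariski open subset of an irreducible variety $Z$, and give it type $(0,0)$. Its intersection complex is then a polarised Hodge module of weight $\dim Z$, functorially. The perverse sheaf underlying an algebraic pure Hodge module is semisimple.
\item The nearby cycles of a mixed Hodge module form a mixed Hodge module, on which $\log T_{\rm un}$ has type $(-1,-1)$. Up to a shift, its weight filtration is the monodromy filtration of $\log T_{\rm un}$ relative to $\psi_fW$. If the original module is pure with polarisation $b$, this is the ordinary monodromy filtration, and $\psi_fb(-,(\log T_{\rm un})^k-)$ polarises the primitive part of the $k$-th layer.
\end{enumerate}

Result {\bf(I)} applies to $\B_n$, to $F_nL$, and to $G(FL_1,\dots,FL_s)_n$ for simple modules $L,L_i$. Indeed, by Lemma \ref{IC}(a) these are intersection complexes of local systems given by the braiding of $\V$. Their local monodromies are generated by commuting full twists. These have finite order, because the Drinfel'd element of $\D(K)$ does.

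\begin{dfn}
A {\bf Hodge system} is a system whose components are mixed Hodge modules, such that the action of $\D(K)$ and the factorization isomorphisms (on their analytic open sets) respect this structure. We let $W_k\X$ be the subsystem with components $W_{k+n}\X_n$.
\end{dfn}

Each $FL(\lambda)$ is a pure Hodge system, and $F\Delta(\lambda)$ is a Hodge system by Lemma \ref{IC}(c). We can shift weights by any integer $a$, by tensoring with the polarised Hodge structure $\cc$ of type $(a,0)$.

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{fusion}, $F(L\ot L')$ consists of the nearby cycles of the pure Hodge modules $G(FL,FL')_n$, and $N=\pm\log T_{\rm un}$. By {\bf(II)} it is a Hodge system, and after a shift of weights we have $W=M$. The components of $F\gr^M_k(L\ot L')$ are therefore pure, and hence semisimple. Now apply Lemma \ref{IC}(b).
\end{proof}

\subsection{Homomorphisms and the Hodge-Riemann relations}

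\begin{lemma}\label{hom}
For Hodge systems $\X,\Y$, the space $\HH=\Hom_\F(\X,\Y)$ has a mixed Hodge structure for which evaluation and composition are Hodge morphisms. Moreover
$$W_l\HH=\{\varphi\mid\varphi(W_k\X)\subseteq W_{k+l}\Y\text{ for all }k\}.$$
\end{lemma}

\begin{proof}
The six operations give a mixed Hodge structure on $\HH'=\bigoplus_n\Hom(\X_n,\Y_n)$, compatible with evaluation and composition. The subspace $\HH$ is cut out by linearity over $\cc$ and $\D(K)$ and by factorization. Each of these conditions on $\varphi$ says that a morphism $\HH''\ot\mathcal M\to\mathcal M'$ of mixed Hodge modules on an analytic open set vanishes on $\varphi\ot\mathcal M$. Here $\HH''$ is the substructure cut out by the preceding conditions.

For a point $x$, let $\Phi_x$ be the composite of the functors $\psi_1\oplus\phi_1$ (unipotent nearby and vanishing cycles) along local coordinates centred at $x$. It is exact and takes mixed Hodge modules to mixed Hodge structures. It is nonzero on a perverse sheaf with nonzero stalk at $x$, so the $\Phi_x$ are jointly faithful. Our condition therefore defines the intersection of the kernels of the Hodge morphisms $\HH''\to\Hom(\Phi_x\mathcal M,\Phi_x\mathcal M')$, and this is a mixed Hodge substructure.

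For the same reason, the right hand side of the formula defines a filtration of $\HH$ by substructures. Its $l$-th layer embeds in $\bigoplus_k\Hom(\gr^W_k\X,\gr^W_{k+l}\Y)$, which is pure of weight $l$. So it is the weight filtration.
\end{proof}

Let $P$ be a finite direct sum of tensor products of two simple modules. We make $FP$ a Hodge system with $W=M$. On each summand we rescale (\ref{pairing}) so that its component of index $\ell$ comes from a polarisation as in {\bf(II)}. The functor $F_\ell$ is faithful by Lemma \ref{IC}(a).

By Lemma \ref{hom}, the algebra $A=\End_\C(P)$ is bigraded, with weights $\leq0$ and with $N\in A^{-1,-1}$. We use the bigrading to identify $A$ with $\gr^WA$, which acts faithfully on $\gr^MP$. From now on $\dagger$ denotes the anti-involution of $A$ obtained from the adjoint on $\gr^WA$. It is antilinear and sends $A^{p,q}$ to $A^{q,p}$. The central element $\Theta=\sqrt{-1}\,N$ is self-adjoint.

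The multiplicity spaces $\HH_{\lambda,k}=\Hom(L(\lambda),\gr^M_kP)$ are pure Hodge structures, and $\HH_\lambda=\bigoplus_k\HH_{\lambda,k}$ is a bigraded $A$-module. The scalar $h_\lambda(x,y)=y^\dagger x$ pairs $\HH_{\lambda,k}$ with $\HH_{\lambda,-k}$, and $h_\lambda(ax,y)=h_\lambda(x,a^\dagger y)$. An element $x\in\HH_{\lambda,k}$ is {\bf primitive} if $k\geq0$ and $N^{k+1}x=0$.

\begin{lemma}\label{HR}
There are constants $c_\lambda\neq0$, and signs $\kappa_k$ independent of $\lambda$, such that
$$c_\lambda\,\kappa_k\,(-1)^p\,h_\lambda(x,\Theta^kx)>0$$
for every nonzero primitive $x\in\HH_{\lambda,k}$ of type $(p,q)$.
\end{lemma}

\begin{proof}
Restrict the polarisation in {\bf(II)} to the Hodge submodule $\cc x\ot F_\ell L(\lambda)$. The result is a polarisation. It is the product of the form $h_\lambda(-,N^k-)$ with the self-duality of $F_\ell L(\lambda)$, up to a sign depending only on $k$. That self-duality is a multiple of a polarisation, by a constant depending only on $\lambda$. Up to these two factors, $(\sqrt{-1})^{p-q}h_\lambda(x,N^kx)$ is therefore positive. Finally, $p+q-k$ depends only on $\lambda$.
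\end{proof}

\section{Projective modules and the quiver}\label{projectives}

We now compare Lemma \ref{HR} with the trace $\epsilon$. The outcome is as follows.

\begin{theo}\label{parity}
Let $H$ be admissible and let $L$, $L'$ be simple $\D(H)$-modules.
\begin{enumerate}[(a)]
\item The number $m(L)$ depends only on the block of $L$, and $\eta(L)\neq0$.
\item If $\Ext^i_{\D(H)}(L,L')\neq0$, then $(-1)^i\eta(L')/\eta(L)$ is a positive real number.
\end{enumerate}
In particular, the quiver of $\D(H)$ is bipartite.
\end{theo}

\subsection{Signs of the projective modules}

\begin{nota}\label{P}
Given finitely many simple objects of $\C$, Lemma \ref{summand} provides a projective module $P$ in $\C$ which contains their projective covers and is a sum of tensor products of two simple objects of $\C'$. We apply Sections \ref{sheaves} and \ref{tensor} to $\C'$ and keep the notation $A=\End(P)$. We put $A_d=\bigoplus_{p+q=d}A^{-p,-q}$.
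\end{nota}

The algebra $A^{0,0}$ acts faithfully on the sum of the primitive parts of the $\HH_\lambda$, preserving types. By Lemma \ref{HR} it is a $C^*$-algebra under $\dagger$. Write $1=\sum_\alpha e_\alpha$ with $e_\alpha$ orthogonal self-adjoint minimal idempotents of $A^{0,0}$. The bigraded algebra $e_\alpha Ae_\alpha$ has only scalars in bidegree $(0,0)$, so it is local. Thus $P_\alpha=e_\alpha P$ is indecomposable. We write $m_\alpha$, $\eta_\alpha$, $\HH_\alpha$, $h_\alpha$ for the data attached to its top.

The layers of $P_\alpha$ are semisimple. Hence $\gr^M_{m_\alpha}P_\alpha$ is its top, and $N^{m_\alpha}$ maps $P_\alpha$ onto its socle. So $N^{m_\alpha}e_\alpha$ spans the socle of $\End_D(P_\alpha)$, and $\eta_\alpha\neq0$.

Let $v_\alpha$ span the line $e_\alpha\HH_{\alpha,m_\alpha}$. We claim that
\begin{equation}\label{regular}
Ae_\alpha\longrightarrow\HH_\alpha,\qquad a\longmapsto av_\alpha
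\end{equation}
is bijective. Since $P_\alpha$ is injective, every nonzero submodule of $Ae_\alpha$ contains $N^{m_\alpha}e_\alpha$, and this element does not kill $v_\alpha$. So the map is injective. Both sides have dimension equal to the multiplicity of the top of $P_\alpha$ in $P$, which proves the claim.

\begin{prop}\label{sign}
If $e_\beta A_de_\alpha\neq0$, then $m_\alpha=m_\beta$ and $(-1)^d\eta_\beta/\eta_\alpha>0$.
\end{prop}

\begin{proof}
The Lefschetz decomposition of $e_\beta\HH_\alpha$ changes degrees by even numbers. So we may assume that there is $a\neq0$ in $e_\beta A^{-p,-q}e_\alpha$, with $p+q=d$, such that $av_\alpha$ is primitive. Then $k=m_\alpha-d\geq0$ and $N^{k+1}a=0$.

The element $a^\dagger$ is nonzero, lies in $e_\alpha A^{-q,-p}e_\beta$, and is killed by $N^{k+1}$. If $m_\beta-d>k$, then $N^{k+1}$ is injective on $\HH_{\beta,m_\beta-d}$, which contradicts (\ref{regular}). Hence $m_\beta\leq m_\alpha$. Since $e_\alpha Ae_\beta\neq0$, the opposite inequality holds too. Write $m$ for the common value. The vector $a^\dagger v_\beta$ is then primitive.

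By (\ref{regular}), the space $e_\alpha A_{2m}e_\alpha$ is spanned by $\Theta^me_\alpha$, and similarly for $\beta$. There are thus scalars $\gamma,\gamma'$ with
$$\Theta^ka^\dagger a=\gamma\,\Theta^me_\alpha,\qquad \Theta^kaa^\dagger=\gamma'\,\Theta^me_\beta .$$
We have $h_\alpha(av_\alpha,\Theta^kav_\alpha)=\gamma\,h_\alpha(v_\alpha,\Theta^mv_\alpha)$. Applying Lemma \ref{HR} to $av_\alpha$ and to $v_\alpha$, we find that $\gamma$ is real and nonzero, of sign $\kappa_k\kappa_m(-1)^p$. Likewise $\gamma'$ has sign $\kappa_k\kappa_m(-1)^q$. As $\epsilon$ is a trace, $\gamma\eta_\alpha=\gamma'\eta_\beta$. Therefore $\eta_\beta/\eta_\alpha$ has sign $(-1)^{p+q}$.
\end{proof}

\subsection{Extensions between simple modules}

To carry these signs over to other modules, we read weights from the grading of $A$. We call a module $X$ {\bf Hodge} if $FX$ has been given the structure of a Hodge system.

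\begin{lemma}\label{graded}
Let $X\in\C$ be Hodge, and let $P$ contain the projective covers of its composition factors.
\begin{enumerate}[(a)]
\item The right $A$-module $\Hom(P,X)$ is graded by weight, and $\Hom(P_\alpha,W_kX)$ is the part of $\Hom(P,X)e_\alpha$ of weight at most $k-m_\alpha$.
\item If $X$ is projective, then $(X,W)$ is a direct sum of indecomposable projective modules, each with a shift of its monodromy filtration. The same holds for each filtered direct summand of $X$.
\item If $X$ has simple top $L(\lambda)$ in weight $k_0$, and $L(\mu)$ occurs in $\gr^W_kX$, then $(-1)^{k-k_0}\eta(L(\mu))/\eta(L(\lambda))>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The grading comes from Lemma \ref{hom}. Since $\Hom(P,-)$ is exact, we may assume that $X$ is pure of weight $k$, and hence semisimple. A nonzero element of $\Hom(P,X)e_\alpha$ then kills $W_{m_\alpha-1}P$ but not $W_{m_\alpha}P$. So this space is concentrated in weight $k-m_\alpha$.

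(b) A graded $A$-module which is projective is a sum of shifts of modules $e_\beta A$, and (a) translates this into the first statement. The second follows from the Krull-Schmidt theorem for filtered modules.

(c) Let $P_\beta$ and $P_\alpha$ cover $L(\lambda)$ and $L(\mu)$. The graded module $\Hom(P,X)$ has simple top, so it is a quotient of $e_\beta A$ with generator in weight $k_0-m_\beta$. By (a), $e_\beta A_de_\alpha\neq0$ for $d=(k_0-m_\beta)-(k-m_\alpha)$. Now use Proposition \ref{sign}.
\end{proof}

\begin{prop}\label{standard}
If $\Ext^i_\C(L(\lambda),\nabla(\mu))\neq0$, then $(-1)^i\eta(L(\mu))/\eta(L(\lambda))>0$.
\end{prop}

\begin{proof}
For $\mu=(U,n)$ and a Hodge module $X$, put
$$s_\mu(X)=\sum_{i,l}(-1)^iv^{\,l-n+1}\dim\Hom_\V\big(U,\gr^W_lH^{-1-i}(F_nX)_0\big)\in\mathbb Z[v^{\pm1}].$$
This is additive on short exact sequences of Hodge systems.

The stratification of $\cc\times\Sym^n(\cc)$ is stable under dilations. Hence restriction identifies the global cohomology of $F_nX$ with its stalk at the origin. Direct images do not lower weights, and inverse images do not raise them. So if $X$ is pure of weight $k$, then $H^{-1-i}(F_nX)_0$ is pure of weight $k+n-1-i$. By (\ref{stalk}) and (iii), we then have $s_\mu(X)=v^kp_\mu(X)$, where
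$$p_\mu(X)=\sum_i(-v^{-1})^i\dim\Ext_\C^i(X,\nabla(\mu)).$$

Normalise $\Delta(\lambda)$ so that its top has weight $0$, and set $d_{\lambda\nu}=\sum_kv^k[\gr_k^W\Delta(\lambda):L(\nu)]$. Lemma \ref{IC}(c) gives $s_\mu(\Delta(\lambda))=\delta_{\lambda\mu}$. Therefore
$$\sum_\nu d_{\lambda\nu}\,p_\mu(L(\nu))=\delta_{\lambda\mu}.$$
Restricting the indices to a finite interval of degrees, we see that $(p_\mu(L(\nu)))$ is the inverse of the unitriangular matrix $(d_{\lambda\nu})$.

Consider the matrices in which $v^j$ occurs in position $(\lambda,\mu)$ only if $(-1)^j\eta(L(\mu))/\eta(L(\lambda))>0$. They form a ring. This ring contains $(d_{\lambda\nu})$ by Lemma \ref{graded}(c), so it contains the inverse as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{parity}]
We have seen that $\eta(L)\neq0$. If $\Hom_D(P(L),P(L'))\neq0$, we can choose gradings for which there is a nonzero map of degree zero. Proposition \ref{sign} then gives $m(L)=m(L')$, which proves (a). The number $\eta$ does not depend on the grading. So (b) follows from Lemma \ref{ext}, Proposition \ref{standard} and (\ref{dual}).
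\end{proof}

\subsection{Loewy lengths}

\begin{cor}\label{loewy}
Let $H$ be admissible and let $L$, $L'$ be simple $\D(H)$-modules.
\begin{enumerate}[(a)]
\item If $X$ is a direct summand of $L\ot L'$ with $N^aX\neq0$ and $N^{a+1}X=0$, then $X$ has Loewy length $2a+1$.
\item The module $L\ot L'$ is semisimple if and only if $c^2$ is diagonalisable on it. This holds, for instance, if no composition factor is repeated.
\item The module $P(L)$ has Loewy length $2m(L)+1$. An indecomposable module in the block of $L$ is projective if and only if $N^{m(L)}$ does not kill it.
\end{enumerate}
\end{cor}

\begin{proof}
By Theorem \ref{parity}, no simple module has a self-extension. So $N$ maps each indecomposable projective module into the square of its radical, that is, $N\in\rad^2\D(H)$. In (a), this shows that the Loewy length is at least $2a+1$. It is at most $2a+1$ by Theorem \ref{main}.

Part (b) is the case $a=0$. A nonzero $N$ forces a repeated factor, because $\gr^M_k\cong\gr^M_{-k}$.

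The argument for (a) also applies to $P(L)$, by Lemma \ref{summand}. Finally, $N^{m(L)}$ maps each indecomposable projective module in the block onto its socle. If it does not kill a module $X$, then one of these projective modules embeds in $X$ and splits off.
\end{proof}

Theorem \ref{main} and parts (a) and (b) also hold for the modules over any admissible quasitriangular Hopf algebra, since such an algebra is a quotient of its double.

\section{Simple splitting trace modules}\label{splitting}

A module $X$ is a {\bf splitting trace module} if the trivial module $\one$ is a direct summand of $X\ot X^*$. For simple modules, this property turns out to depend only on the block.

\begin{theo}\label{split}
Let $H$ be admissible, let $L$ be a simple $\D(H)$-module, and put $a=m(\one)-m(L)$. Then $a\geq0$, and the trivial submodule of $L\ot L^*$ lies in $M_{-a}$ but not in $M_{-a-1}$. Moreover, $L$ is a splitting trace module if and only if $P(L)$ and $P(\one)$ have the same Loewy length.
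\end{theo}

\begin{proof}
We shift the gradings of $L$ and $L^*$ into range, and shift that of $\one$ accordingly. Let $x$ span the one-dimensional space $\Hom(\one,L\ot L^*)$. Let $b$ be the integer such that the image of $x$ lies in $M_{-b}$ but not in $M_{-b-1}$. Since $Nx=0$, we have $b\geq0$. By (\ref{pairing}), the adjoint $x^\dagger$ spans $\Hom(L\ot L^*,\one)$. It vanishes on $M_{b-1}$ but not on $M_b$.

\medskip
{\it The module $L$ is a splitting trace module if and only if $b=0$.} If $x$ splits, then $b=0$, since $M$ is compatible with direct sums. Conversely, suppose that $b=0$. The element $x$ spans a mixed Hodge structure, so it is homogeneous. Its image in $\Hom(\one,\gr_0^M(L\ot L^*))$ is thus nonzero, homogeneous and primitive. Lemma \ref{HR} gives $x^\dagger x\neq0$, so $x$ splits.

\medskip
{\it We have $b=a$.} We compute weights in the projective module $Y=P(L)\ot L^*$. For simple modules $L_1,L_2$, the locality of nearby cycles gives
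$$G(FL_1*FL_2,\,FL^*)=\psi_{z_1-z_2}\,G(FL_1,FL_2,FL^*)$$
on the locus where the two remaining marks differ. Let $P$ be as in Notation \ref{P}, with $P(L)$ as a summand. By {\bf(II)}, the components of $G(FP,FL^*)$ are mixed Hodge modules, and their weight filtration is induced by that of $FP$. A second application of {\bf(II)} makes
$$FP*FL^*\cong F(P\ot L^*)$$
a Hodge system. After a shift, its weight filtration $W$ is the relative monodromy filtration. That is, it induces on each $F(\gr^M_kP)*FL^*$ the monodromy filtration centred at $k$.

Relative monodromy filtrations are unique, so $W$ respects the decomposition of $FP$ into indecomposable summands. Hence $Y$ is a filtered summand of a projective Hodge module.

The socle of $P(L)$ is its layer $-m(L)$, and its top is its layer $m(L)$. So $Y$ has a submodule and a quotient isomorphic to $L\ot L^*$. On these, $W$ induces the monodromy filtration centred at $-m(L)$ and at $m(L)$ respectively. Thus $Y$ has a trivial submodule in weight $-m(L)-b$ and a trivial quotient in weight $m(L)+b$.

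On the other hand, $\Hom(\one,Y)\cong\Hom(L,P(L))$ is one-dimensional, so $P(\one)$ occurs exactly once in $Y$. By Lemma \ref{graded}(b), applied with a larger $P$, the two weights differ by $2m(\one)$. Therefore $m(L)+b=m(\one)$. Corollary \ref{loewy}(c) completes the proof.
\end{proof}

\begin{ex}
Take $H=\Lambda_{n,d}$ over $\cc$. Its double has blocks of Loewy length one or three \cite{EGST}, so $m$ takes the values $0$ and $1$. By Corollary \ref{loewy}, each indecomposable summand of $L\ot L'$ is simple or projective. By Theorem \ref{split}, the simple splitting trace modules are the non-projective ones. By Theorem \ref{parity}, the cycles in the quiver have even length. These three facts were obtained in \cite{EGST} by explicit calculation.
\end{ex}

\appendix
\section{Appendix: Reduction to Nichols algebras}

It remains to pass from the algebras $B\#K$ to all admissible Hopf algebras. Replacing $H$ by $H^*$, or by a cocycle deformation, preserves the braided category of $\D(H)$-modules up to reversal. Our theorems are trivial when $H$ is semisimple. So the following proposition is enough.

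\begin{prop}\label{reduction}
Suppose that the coradical $K$ of $H$ is a Hopf subalgebra and a Kac algebra. Then $H$ is a cocycle deformation of $B\#K$ for some Nichols algebra $B$.
\end{prop}

For pointed Hopf algebras with abelian group, this is due to I. Angiono \cite{An} and to I. Angiono and A. Garc\'ia Iglesias \cite{AG}. The general questions are discussed in \cite{AS,AAGMV}, and their link with rigidity is developed by E. Meir \cite{Me}.

Call a Hopf algebra $E$ {\bf rigid} if $\Ext^3_{\D(E)}(\cc,\cc)=0$. The case of Theorem \ref{parity} already proved shows that every finite-dimensional $B\#K$ is rigid.

\begin{lemma}\label{deform}
Let $H$ have a finite Hopf algebra filtration such that $E=\gr H=\bigoplus_{n\geq0}E_n$ is rigid.
\begin{enumerate}[(a)]
\item If the filtration is increasing, then $H$ is a cocycle deformation of $E$.
\item Let the filtration be increasing or decreasing. Suppose that it is compatible with a non-negative Hopf algebra grading of $H$, and that the two resulting gradings of $E$ have the same part $K$ of degree zero. Then $H\cong E$ as graded Hopf algebras, by a map which is the identity on $K$.
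\end{enumerate}
\end{lemma}

\begin{proof}
We use the normalised Gerstenhaber-Schack bicomplex \cite{GS}, with terms in $\Hom(E^{\ot p},E^{\ot q})$ for all $p,q\geq0$. Its total cohomology is $\Ext^*_{\D(E)}(\cc,\cc)$ by \cite{Ta}. We identify $H$ with $E$ as a vector space, preserving the unit and the counit.

(a) Regard $H$ as a coquasi-bialgebra with trivial associator. Its associator, multiplication and comultiplication differ from those of $E$ by maps which lower the degree. Let $(\phi_r,\mu_r,\delta_r)$ be the first nonzero differences, of degree $-r$.

Consider the pentagon axiom, quasi-associativity, the multiplicativity of the coproduct and coassociativity. Their parts of degree $-r$ say that $(\phi_r,\mu_r,\delta_r,0)$ is, with the usual signs, a total $3$-cocycle. So it is the coboundary of a cochain
$$(\sigma,\rho,\xi)\in\Hom(E^{\ot2},\cc)\oplus\Hom(E,E)\oplus E^{\ot2}$$
of degree $-r$. Since $E^{\ot2}$ has no negative degrees, $\xi=0$.

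Now twist by $\varepsilon\ot\varepsilon\pm\sigma$ and transport the structure along $1\pm\rho$. With the appropriate signs, we obtain a coquasi-bialgebra which agrees with $E$ up to and including degree $-r$. After finitely many steps we reach $E$ itself. The composite twist takes a trivial associator to a trivial associator, so it is a Hopf $2$-cocycle.

(b) We run the same procedure, with cochains of degree zero for the given grading and of nonzero degree for the grading defined by the filtration. The components $\sigma$ and $\xi$ can then involve only $K$, and so they vanish. Hence no twist occurs. The maps $\rho$ vanish on $K$ for the same reason.
\end{proof}

\begin{proof}[Proof of Proposition \ref{reduction}]
The coradical filtration gives $\gr H=R\#K$, where $R$ is a connected, coradically graded Hopf algebra in $\V$ \cite{AS}. Put $R^{(0)}=R$. Let $R^{(k+1)}$ be the graded Hopf algebra associated with $R^{(k)}$, using the powers of the augmentation ideal when $k$ is even and the coradical filtration when $k$ is odd. Each $R^{(k)}$ inherits the grading of $R$, in addition to its new grading. Let $U_k$ be its part of new degree one.

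For even $k$, the space $U_k$ is the space of primitive elements of $R^{(k)}$, and it embeds in the space $U_{k+1}$ of indecomposables. For odd $k$, the space $U_k$ generates $R^{(k)}$, and it is contained in the space $U_{k+1}$ of primitive elements. In both cases $\dim U_k\leq\dim U_{k+1}$, with equality exactly when $R^{(k)}$ is the Nichols algebra of $U_k$. These dimensions are bounded by $\dim R$, so equality holds for some $k$.

For this $k$, the Hopf algebra $R^{(k)}\#K$ is rigid. Repeated use of Lemma \ref{deform}(b), with the grading inherited from $R$, gives $R^{(k)}\cong R^{(k-1)}\cong\dots\cong R$ as Hopf algebras in $\V$. So $R$ is generated by its primitive elements. Being coradically graded, it is a Nichols algebra. Lemma \ref{deform}(a) now applies to $H$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AAGMV} N. Andruskiewitsch, I. Angiono, A. Garc\'ia Iglesias, A. Masuoka and C. Vay, Lifting via cocycle deformation, {\it J. Pure Appl. Algebra} 218 (2014).
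\bibitem{AS} N. Andruskiewitsch and H-J. Schneider, Pointed Hopf algebras, in {\it New directions in Hopf algebras}, MSRI Publ. 43 (2002).
\bibitem{An} I. Angiono, On Nichols algebras of diagonal type, {\it J. Reine Angew. Math.} 683 (2013).
\bibitem{AG} I. Angiono and A. Garc\'ia Iglesias, Liftings of Nichols algebras of diagonal type II. All liftings are cocycle deformations, {\it Selecta Math.} 25 (2019).
\bibitem{Bei} A. Beilinson, How to glue perverse sheaves, in Lecture Notes in Math. 1289 (1987).
\bibitem{BB} A. Beilinson and J. Bernstein, A proof of Jantzen conjectures, {\it Adv. Soviet Math.} 16 (1993).
\bibitem{BT} G. Bellamy and U. Thiel, Highest weight theory for finite-dimensional graded algebras with triangular decomposition, {\it Adv. Math.} 330 (2018).
\bibitem{Bes} Yu. Bespalov, Crossed modules and quantum groups in braided categories, {\it Appl. Categ. Structures} 5 (1997).
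\bibitem{Bez} R. Bezrukavnikov, On tensor categories attached to cells in affine Weyl groups, arXiv:math/0010089.
\bibitem{BFS} R. Bezrukavnikov, M. Finkelberg and V. Schechtman, {\it Factorizable sheaves and quantum groups}, Lecture Notes in Math. 1691 (1998).
\bibitem{Ch} H-X. Chen, Irreducible representations of a class of quantum doubles, {\it J. Algebra} 225 (2000).
\bibitem{DNP} C. Drupieski, D. Nakano and B. Parshall, Differentiating the Weyl generic dimension formula with applications to support varieties, {\it Adv. Math.} 229 (2012).
\bibitem{EGST} K. Erdmann, E.L. Green, N. Snashall and R. Taillefer, Representation theory of the Drinfel'd doubles of a family of Hopf algebras, {\it J. Pure Appl. Algebra} 204 (2006); arXiv:math/0410017.
\bibitem{EG} P. Etingof and S. Gelaki, On the exponent of finite-dimensional Hopf algebras, {\it Math. Res. Lett.} 6 (1999).
\bibitem{FH} R. Fujita and D. Hernandez, Monoidal Jantzen filtrations, arXiv:2402.13544.
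\bibitem{GV} G.A. Garc\'ia and C. Vay, Simple modules of small quantum groups at dihedral groups, arXiv:2012.09323.
\bibitem{GS} M. Gerstenhaber and S.D. Schack, Algebras, bialgebras, quantum groups, and algebraic deformations, {\it Contemp. Math.} 134 (1992).
\bibitem{KS} M. Kapranov and V. Schechtman, Shuffle algebras and perverse sheaves, {\it Pure Appl. Math. Q.} 16 (2020); arXiv:1904.09325.
\bibitem{Ma} Z.Y. Ma, Weight filtration of Hurwitz spaces and quantum shuffle algebras, arXiv:2601.03871.
\bibitem{Me} E. Meir, Geometric perspective on Nichols algebras, {\it J. Algebra} 601 (2022).
\bibitem{PV} B. Pogorelsky and C. Vay, On the representation theory of the Drinfeld double of the Fomin-Kirillov algebra $\mathcal{FK}_3$, {\it Algebr. Represent. Theory} 22 (2019).
\bibitem{Sa1} M. Saito, Modules de Hodge polarisables, {\it Publ. RIMS} 24 (1988).
\bibitem{Sa2} M. Saito, Mixed Hodge modules, {\it Publ. RIMS} 26 (1990).
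\bibitem{Se} V. Serganova, On the superdimension of an irreducible representation of a basic classical Lie superalgebra, in Lecture Notes in Math. 2027 (2011).
\bibitem{SCZ} H. Sun, H-X. Chen and Y. Zhang, Representations of the Drinfeld doubles of pointed rank one Hopf algebras, arXiv:2510.18216.
\bibitem{Ta} R. Taillefer, Cohomology theories of Hopf bimodules and cup-product, {\it Algebr. Represent. Theory} 7 (2004).
\bibitem{Va} C. Vay, On projective modules over finite quantum groups, {\it Transform. Groups} 24 (2019).
\end{thebibliography}

\end{document}
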